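\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}
\newtheorem{pp}{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\Re}{\operatorname{Re}}

\title[Semilinear diffusion in rough media]{An Inverse Problem for Semilinear Diffusion in Rough Anisotropic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a rough medium from local measurements for the heat equation with a power nonlinearity. For a general symmetric diffusion on a compact space, we give a necessary and sufficient condition for two media to have the same data. We deduce uniqueness for all continuous and all piecewise continuous Riemannian metrics, a class in which unique continuation fails.
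\end{abstract}

\maketitle

\section{Introduction}

Composite materials conduct heat anisotropically. Their parameters jump across interfaces and vary irregularly between them. In thermal testing one tries to find these parameters by heating a small part of the body and recording the temperature. We ask what such an experiment reveals when the body also produces or absorbs heat at a rate given by a power of the temperature.

Let $M$ be a closed connected smooth manifold. A \emph{medium} on $M$ consists of a measurable Riemannian metric $g$ and a probability measure $\mu$, bounded above and below by positive multiples of a smooth metric and of its volume. Let $A$ be the self-adjoint operator in $L^2(\mu)$ associated with the form $\int_M |du|_g^2\,d\mu$. In coordinates $A=-\rho^{-1}\operatorname{div}(\sigma\nabla)$, where $d\mu=\rho\,dx$ and $\sigma=\rho g^{-1}$. Fix $T>0$, an integer $m\ge2$ and a real number $a\ne0$. The temperature solves
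\begin{equation}\label{eq_problem}
\partial_tu+Au=au^m+f \quad\text{for } 0<t<T,\qquad u|_{t=0}=0 .
\end{equation}
The source $f$ is small and is supported in an open set $\omega\subset M$. We measure
\[
\Lambda f=u(T,x_0)
\]
at one point $x_0\in M$, which need not lie in $\omega$.

When $a=0$ and $u$ is observed on all of $\omega$ at all times, the recovery of $(M,g)$ is a form of Gel'fand's problem. For smooth metrics it is solved by the boundary control method and Tataru's unique continuation theorem \cite{BK,Ta}; see \cite{HLYZ} for the heat equation. Metrics of Zygmund class $C^2_*$ are treated in \cite{AKKLT}, and Lipschitz metrics with a synthetic lower Ricci bound in \cite{HL}. These methods stop at Lipschitz regularity. In dimension at least three, unique continuation fails for H\"older coefficients of every order below one \cite{Pl,Mi,Man}, and $A$ can even have compactly supported eigenfunctions \cite{Fi}. Linear measurements made outside the support of such an eigenfunction neither excite nor detect it. We show that for \eqref{eq_problem} the metric can be recovered without unique continuation.

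\subsection{Main results}
We call a metric $g_0$ \emph{piecewise continuous} if there are disjoint connected open sets $\Omega_1,\dots,\Omega_N$, whose union has full measure, such that:
\begin{itemize}
\item $g_0|_{\Omega_i}$ extends to a continuous metric on $\overline{\Omega_i}$;
\item any two of the sets are joined by a chain in which consecutive sets are, near some point, the two sides of a $C^1$ hypersurface.
\end{itemize}
Continuous metrics are the case $N=1$. There is no restriction on the size of the jumps.

\begin{assumption}\label{assum_g}
There is a piecewise continuous metric $g_0$ with $g_0\le g\le(1+\ep_0)g_0$ almost everywhere, where $\ep_0=\ep_0(g_0)>0$ is the constant in Proposition \ref{pp_reduced}.
\end{assumption}

\begin{thm}\label{thm1}
For $k=1,2$, let $(M_k,g_k,\mu_k)$ be media satisfying Assumption \ref{assum_g}, let $\omega_k\subset M_k$ be nonempty open sets, and let $x_k\in M_k$ be the observation points. Let $\psi:\omega_1\to\omega_2$ be a homeomorphism. Suppose that
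\[
\Lambda_1(f\circ\psi)=\Lambda_2(f)
\]
for all real $f\in C_c((0,T)\times\omega_2)$ of sufficiently small supremum norm. Then $\psi$ extends to a bi-Lipschitz homeomorphism $\Psi:M_1\to M_2$ with
\[
\Psi^*g_2=g_1\ \text{ a.e.},\qquad \Psi_*\mu_1=\mu_2,\qquad \Psi(x_1)=x_2 .
\]
\end{thm}

The manifold, the interfaces and the medium on $\omega$ are all unknown, and $T$ is arbitrary. The theorem is false for $a=0$, even for smooth metrics. Indeed, write the round metric of $S^n$, $n\ge3$, as $dr^2+g_r$ in polar coordinates about $x_0$. Change $g_r$ away from $\omega$ without changing its volume form. The heat kernel with pole $x_0$ is the same radial function as before, so the linear data do not change.

Theorem \ref{thm1} follows from a result that describes the information in $\Lambda$ exactly and needs no manifold. Let $X$ be a compact metrizable space, let $\mu$ be a probability measure of full support, and let $A\ge0$ be a self-adjoint operator in $L^2(X,\mu)$.

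\begin{assumption}\label{assum_A}
The kernel of $A$ consists of the constants. For $t>0$ the operator $e^{-tA}$ has a continuous nonnegative integral kernel, and $e^{-tA}b\to b$ uniformly as $t\to0$ for $b\in C(X)$. The operators $e^{-\theta A}$ are bounded on $C(X)$ uniformly in each sector $|\arg\theta|\le\theta_*<\pi/2$.
\end{assumption}

This holds for every medium in the above sense, see Section \ref{subsec_rough}, and for every finite connected weighted graph. The available source profiles are described by a real vector space $H$ and a linear map $\iota:H\to C(X;\R)$. A \emph{source} is a finite sum $\sum_j\chi_j(t)h_j$ with $h_j\in H$ and real $\chi_j\in C_c^\infty((0,T))$, and it enters \eqref{eq_problem} through $\iota$. The space $H$ may be one-dimensional.

Let $\B$ be the smallest closed subalgebra of $C(X;\R)$ that contains the constants and $\iota H$ and is invariant under all $e^{-tA}$. We call it the \emph{reduced algebra}. It is the algebra of continuous functions on a quotient of $X$. For a finite Markov chain this quotient is the coarsest lumping \cite{KS} on whose cells the profiles are constant. For example, the two ends of a path with three vertices are merged if only the middle vertex is heated.

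\begin{thm}\label{thm2}
For $k=1,2$, let $(X_k,\mu_k,A_k)$ satisfy Assumption \ref{assum_A}, let $x_k\in X_k$, and let $\iota_k:H\to C(X_k;\R)$ be linear. Suppose there is $h_*\in H$ such that $\iota_1h_*$ and $\iota_2h_*$ are nonnegative and not identically zero. Then the following are equivalent.
\begin{itemize}
\item[(i)] $\Lambda_1f=\Lambda_2f$ for all sources $f$ such that $\iota_1f$ and $\iota_2f$ have sufficiently small supremum norm.
\item[(ii)] There is an isometric unital algebra isomorphism $\mathcal J:\B_1\to\B_2$ with
\[
\mathcal J\iota_1=\iota_2,\qquad \mathcal Je^{-tA_1}=e^{-tA_2}\mathcal J,\qquad (\mathcal Jb)(x_2)=b(x_1)\quad (b\in\B_1).
\]
\end{itemize}
\end{thm}

Thus $\Lambda$ and the quotient diffusion determine each other, and this applies to all bounded measurable media. We do not know whether, in dimension at least three, the quotient can be nontrivial for a medium that violates Assumption \ref{assum_g}. We make no claim about the linear problem.

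Inverse problems for semilinear parabolic equations were studied by first order linearization in \cite{Is}. Higher order linearization was introduced for wave equations in \cite{KLU} and for elliptic equations in \cite{FO,LLLS}. For reaction-diffusion equations see \cite{KLL,FKU}. These works use smooth principal coefficients. For the linear Calder\'on problem, recent preprints prove uniqueness for smooth metrics \cite{OA1} and for some H\"older scalar conductivities \cite{Liu}, and nonuniqueness for bounded measurable ones \cite{OA2}. We know of no published counterpart of Theorem \ref{thm1} for continuous anisotropic metrics in dimension at least three. Theorem \ref{thm2} is analogous to the uniqueness of minimal realizations in control theory \cite{Su}. There the isomorphism is a nonlinear change of state, whereas here it is induced by a map of the underlying spaces.

We use higher linearizations to create new modes from products of old ones. At the zero solution we obtain only the resonant components of these products. To obtain the others, we linearize along a spatially constant solution that blows up, and we compare the two ways of passing the blow-up time in the complex plane. Complex continuation around blow-up goes back to Masuda \cite{Mas}. The difference of the two continuations is a Stokes phenomenon of the kind found for saddle-nodes in \cite{MR}, and the monodromy of higher variational equations is used in \cite{MRS} to prove non-integrability. Linearization along a nonzero trajectory is the idea of Coron's return method \cite{Co}, and the repeated generation of modes resembles the saturation method of \cite{AS}. Proposition \ref{pp_reduced} is in the spirit of Newman's theorem on periodic transformations \cite{Ne}.

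Section \ref{sec_well} treats the direct problem in real and complex time. In Section \ref{sec_prelim} we prove that the quotient is trivial under Assumption \ref{assum_g}, and we set up the higher linearizations. Sections \ref{sec_zero} and \ref{sec_blow} deal with resonant and nonresonant interactions. The theorems are proved in Section \ref{sec_rec}.

\section{Local well-posedness}\label{sec_well}

This section applies to a space satisfying Assumption \ref{assum_A}, and to a disjoint union of two such spaces. Put $E=C(X;\C)$. The operators $e^{-tA}$ are positive contractions on $E$. They are Hilbert--Schmidt on $L^2$ and map $L^2$ boundedly into $E$. Hence $A$ has discrete spectrum, $\sum_\lambda e^{-t\lambda}<\infty$, and the eigenprojections satisfy $\|P_\lambda\|_{E\to E}\le C_te^{t\lambda}$ for every $t>0$. Therefore
\begin{equation}\label{eq_exp}
e^{-\theta A}=\sum_\lambda e^{-\theta\lambda}P_\lambda,\qquad \Re\theta>0,
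\end{equation}
with absolute convergence in the operator norm of $E$. We put $P_\nu=0$ if $\nu$ is not an eigenvalue. Finite sums of eigenfunctions are dense in $E$, so the semigroup is strongly continuous in each sector.

All solutions are mild solutions. For $\Re\theta>0$ we write $\Phi^\theta(u_0)=u(1)$ if $u\in C([0,1];E)$ solves
\begin{equation}\label{eq_flow}
u(s)=e^{-s\theta A}u_0+\theta a\int_0^se^{-(s-s')\theta A}u(s')^m\,ds' .
\end{equation}

\begin{pp}\label{pp_well}
\begin{itemize}
\item[(a)] For $f$ in a small ball of $L^1((0,T);E)$, the problem \eqref{eq_problem} has a unique solution in $C([0,T];E)$. It is the limit of the Picard iterates and depends holomorphically on $f$.
\item[(b)] The map $(\theta,u_0)\mapsto\Phi^\theta(u_0)$ is holomorphic on an open set. This set contains all $(\theta,0)$. Given a sector and a bounded set of data $u_0$, it contains $(\theta,u_0)$ for all sufficiently small $\theta$ in the sector.
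\item[(c)] Every derivative $D^j\Phi^\theta(u_0)$, $j\ge1$, regarded as an operator from the $j$-th projective tensor power of $E$ to $E$, is a norm limit of operators of finite rank.
\end{itemize}
\end{pp}

\begin{proof}
Part (a) and the last statement of (b) follow from the contraction principle. Uniqueness follows from Gronwall's inequality. Both sides of \eqref{eq_flow} are holomorphic in $(\theta,u_0,u)$ with values in $C([0,1];E)$, since they are locally bounded and holomorphic for each $s$. The linearization in $u$ is the identity minus a Volterra operator, so it is invertible. The implicit function theorem gives the rest of (b).

For (c), differentiate \eqref{eq_flow} $j$ times in $u_0$. Omitting the interval $1-\eta<s'<1$ from the integral changes the result by $O(\eta)$ in norm. What remains is $e^{-\eta\theta A}$ composed with a bounded operator, and \eqref{eq_exp} applies.
\end{proof}

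Near $u_0=0$ we have $\Phi^\theta\circ\Phi^{\theta'}=\Phi^{\theta+\theta'}$, by analytic continuation from real times.

\section{Preliminaries}\label{sec_prelim}

\subsection{Rough metrics}\label{subsec_rough}
Let $(M,g,\mu)$ be a medium. Its intrinsic distance is
\[
d(x,y)=\sup\{w(x)-w(y):\ w \text{ Lipschitz},\ |dw|_g\le1\text{ a.e.}\},
\]
and it is comparable to a smooth Riemannian distance. We use three known facts.
\begin{itemize}
\item The heat kernel $p_t(x,y)$ is continuous and satisfies Gaussian upper and lower bounds \cite{SC}.
\item On a doubling space, a Gaussian upper bound implies that $e^{-\theta A}$ is bounded on $L^\infty$ uniformly in each sector $|\arg\theta|\le\theta_*<\pi/2$ \cite[Chapter 7]{Ou}.
\item As $t\to0$, we have $-4t\log p_t(x,y)\to d(x,y)^2$ uniformly on $M\times M$ \cite{No}.
\end{itemize}
The first two give Assumption \ref{assum_A}. The next proposition reduces Theorem \ref{thm1} to Theorem \ref{thm2}.

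\begin{pp}\label{pp_reduced}
For each piecewise continuous $g_0$ there is $\ep_0>0$ with the following property. Let $(M,g,\mu)$ be a medium with $g_0\le g\le(1+\ep_0)g_0$, and let $\omega$ be a nonempty open set. Then the reduced algebra for the profiles $C_c(\omega;\R)$ is $C(M;\R)$.
\end{pp}

\begin{proof}
Write $x\sim x'$ if $b(x)=b(x')$ for all $b\in\B$, and let $[x]$ be the class of $x$. By the Stone--Weierstrass theorem, $\B$ consists of all continuous functions that are constant on classes. Let $Z$ be the set of points whose class is a single point. Then $\omega\subset Z$, and we must show that $Z=M$.

\emph{Step 1.} The classes are equidistant:
\begin{equation}\label{eq_equi}
d(x,[y])=d(x',[y])\qquad\text{if } x\sim x' .
\end{equation}
Indeed, $\B$ is separable, so some nonnegative $b\in\B$ has zero set $[y]$. For $\eta>0$ the function $e^{-tA}(\eta-b)_+$ lies in $\B$. By the third fact above,
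\[
-4t\log\big(e^{-tA}(\eta-b)_+\big)(x)\to d(x,\{b<\eta\})^2 .
\]
The limit is therefore constant on classes. Letting $\eta\to0$ gives \eqref{eq_equi}. In particular, $d(x,z)=d(x',z)$ for $z\in Z$ and $x\sim x'$. It follows that $Z$ is closed.

In the next two steps we suppose that a $C^1$ hypersurface divides a neighborhood of a point $p$ into open sets $D\subset Z$ and $D'\subset\Omega_i$. We prove that $p$ is an interior point of $Z$.

\emph{Step 2.} Put $\kappa=1+\ep_0$. Shrink the neighborhood and choose coordinates in which the Euclidean metric $e$ satisfies
\[
e\le g\le\kappa^2e\ \text{ on } D',\qquad g\ge K^{-2}e\ \text{ on } D\cup D' .
\]
Here $K\ge1$ depends only on $g_0$. For $x\in D'$ near $p$, let $s(x)$ be the Euclidean distance from $x$ to $\overline D$. For $y$ near $p$ we have
\begin{equation}\label{eq_dist}
\begin{aligned}
d(x,y)&\ge\min\big\{|x-y|,\ s(x)+K^{-1}(|x-y|-s(x))\big\},\\
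d(x,y)&\le\kappa|x-y|\qquad\text{if } |x-y|\le s(x).
\end{aligned}
\end{equation}
For the first inequality, use its right side, truncated at a constant, as a test function of $y$. For the second, note that every test function is $\kappa$-Lipschitz on the ball of radius $s(x)$ about $x$.

Let $x'\sim x$. Then $x'$ is near $p$, since $d(x',p)=d(x,p)$, and $x'\in D'$. Put $s=s(x)$ and let $z\in\partial D$ be a Euclidean nearest point to $x$. Thus $x=z+s\nu$, where $\nu$ is the outer unit normal of $D$ at $z$. By Step 1 and \eqref{eq_dist},
\[
\kappa s(x')\ge d(x',\overline D)=d(x,\overline D)\ge s,\qquad d(x',z)=d(x,z)\le\kappa s .
\]
Another application of \eqref{eq_dist} gives $|x'-z|\le\kappa's$ with $\kappa'=K\kappa-(K-1)/\kappa$. Since $\partial D$ is $C^1$ and $s(x')\ge s/\kappa$, we also have $(x'-z)\cdot\nu\ge(1/\kappa-o(1))s$ as $x\to p$. Hence
\[
|x'-x|^2\le\big(\kappa'^2-2/\kappa+1+o(1)\big)s^2 .
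\]
Let $\delta(x)$ be the Euclidean diameter of $[x]$. We fix $\ep_0$, depending only on $K$, so small that $\kappa^2<4/3$ and
\begin{equation}\label{eq_flat}
\delta(x)\le s(x)/100\qquad\text{for all } x\in D' \text{ near } p .
\end{equation}

\emph{Step 3.} Suppose that $\delta(y_0)>0$ for some $y_0\in D'$ very close to $p$. Put $s=s(y_0)$ and let $B$ be the Euclidean ball of radius $s/4$ about $y_0$. On $B$ we have $|y-z|\le d(y,z)\le\kappa|y-z|$ by \eqref{eq_dist}, and $\delta\le s/80$ by \eqref{eq_flat}. We construct points $y_j$ with
\begin{equation}\label{eq_double}
|y_{j+1}-y_j|\le4\delta(y_j),\qquad \delta(y_{j+1})>2\delta(y_j).
\end{equation}
Given $y_0,\dots,y_j$, choose $y,y'\in[y_j]$ with $|y-y'|=r=\delta(y_j)$ and put $y_{j+1}=y+3(y-y')$. The first inequality in \eqref{eq_double} holds. Moreover $|y_{j+1}-y_0|\le8\delta(y_j)\le s/10$, so $[y_j]$ and $[y_{j+1}]$ lie in $B$.

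Suppose $\delta(y_{j+1})\le2r$. For $z\in[y_{j+1}]$ put $v=(z-y)/r$ and $v_0=(y-y')/r$. Then $|v-3v_0|\le2$, which says that $|v|^2\le6v\cdot v_0-5$. Thus $v\ne0$ and
\[
|v+v_0|^2=|v|^2+2v\cdot v_0+1\ge\tfrac43|v|^2 .
\]
Since $\kappa^2<4/3$, this gives $d(y',[y_{j+1}])>d(y,[y_{j+1}])$, contrary to \eqref{eq_equi}. So \eqref{eq_double} holds for all $j$, which is impossible because $\delta$ is bounded on $B$. Hence $p$ is interior to $Z$.

\emph{Step 4.} Suppose $\Omega_i$ meets the interior of $Z$ but is not contained in it. As $\Omega_i$ is connected, there is a small coordinate ball $D\subset Z$ with a boundary point $p\in\Omega_i$ that is not interior to $Z$. This contradicts Step 3. Therefore $\Omega_i\subset Z$. Step 3 also shows that each set following $\Omega_i$ in a chain meets the interior of $Z$. Since $\omega$ meets some $\Omega_i$, the closed set $Z$ contains all of them, and $Z=M$.
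\end{proof}

\subsection{Continuation of the data}
From here until Section \ref{sec_rec} we assume statement (i) of Theorem \ref{thm2}. We work on the disjoint union $X=X_1\sqcup X_2$ with $A=A_1\oplus A_2$. We identify $h\in H$ with the function $(\iota_1h,\iota_2h)$ on $X$, and write $H_\C$ for the complex span of these functions. Let $\one$ be the constant function $1$ on $X$, and put
\[
\Ob u=u(x_1)-u(x_2).
\]
The \emph{elementary maps} are
\[
u\mapsto u+h\quad(h\in H_\C),\qquad u\mapsto\Phi^\theta(u)\quad(\Re\theta>0),\qquad u\mapsto\zeta u\quad(\zeta^{m-1}=1).
\]
A \emph{word} is a finite composition of elementary maps, taken on its natural open domain in $E$.

\begin{lm}\label{lm_words}
If a word $w$ is defined at $0$, then $\Ob w(0)=0$.
\end{lm}

\begin{proof}
Multiplication by $\zeta$ commutes with the flows, preserves $H_\C$ and fixes $0$, so these maps can be removed. By continuity we may append a short flow. It thus suffices to consider the final state $u_n$ of
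\[
u_0=0,\qquad u_j=\Phi^{\theta_j}(u_{j-1}+h_j),\quad 1\le j\le n,
\]
with all $h_j$ in the complexification of a fixed finite-dimensional subspace of $H$. The admissible parameters $(\theta_j,h_j)_{j\le n}$ form an open set, on which $\Ob u_n$ is holomorphic.

This set is connected. To see this, take $j=n,n-1,\dots,1$ in turn, shrink $\theta_j$ along its ray until it is very small, and then shrink $h_j$ to $0$. The states stay bounded, so the later, very short flows remain defined by Proposition \ref{pp_well}(b). When all $h_j$ vanish, every choice of the $\theta_j$ is admissible.

It remains to treat small real $h_j$ and $\theta_j>0$ with $\sum\theta_j<T$. By analyticity along rays, (i) holds for all sources in a small ball of $L^1((0,T);E)$. Take $f=\sum\chi_jh_j$, where the $\chi_j\ge0$ have integral one and concentrate at the times $T-\theta_j-\dots-\theta_n$. By strong continuity of the semigroup, $u(T)\to u_n$. Hence $\Ob u_n=0$.
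\end{proof}

Multiplying $u$ by a complex number $z$ with $z^{m-1}=(m-1)a$ preserves Lemma \ref{lm_words}. Until Section \ref{sec_rec} we use only this lemma, so we may assume that
\[
a=1/(m-1).
\]

\subsection{The higher order linearizations}
Let $E^{(j)}$ be the space of symmetric tensors in the completed $j$-th projective tensor power of $E$. We denote the symmetric product by $\odot$ and the pointwise product by juxtaposition. Put
\[
J^k=E^{(1)}\oplus\dots\oplus E^{(k)},\qquad J^0=0 .
\]
For $\xi\in J^k$ we write $\tp_k\xi$ for its component in $E^{(k)}$. If a function $Q$ is holomorphic near $u$, we define a bounded functional on $J^k$ by
\[
\langle v_1\odot\dots\odot v_j,Q\rangle_u=D^jQ(u)[v_1,\dots,v_j].
\]
A map $\Phi$ that is holomorphic near $u$ induces an operator $\Phi_*$ on $J^k$ with $\langle\Phi_*\xi,Q\rangle_{\Phi(u)}=\langle\xi,Q\circ\Phi\rangle_u$. By the chain rule,
\begin{equation}\label{eq_push}
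\Phi_*(v_1\odot\dots\odot v_j)=\sum_{\pi}\ \bigodot_{I\in\pi}D^{|I|}\Phi(u)[(v_i)_{i\in I}],
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,j\}$. So $\Phi_*$ preserves each $J^j$, and its diagonal blocks are the tensor powers of $D\Phi(u)$. By Proposition \ref{pp_well}, the operator $\Phi^\theta_*$ is compact and is norm continuous in $(\theta,u)$.

Let $\mathcal I$ be the smallest family of holomorphic functions on open subsets of $E$ that contains $\Ob$, is closed under composition on the right with elementary maps, and is closed under differentiation in directions $h\in H_\C$. Each member is obtained from a function $\Ob\circ w$ by differentiating in translation parameters of the word $w$. By Lemma \ref{lm_words}, each member that is defined at $0$ vanishes there. Put
\[
\D^k_u=\{\xi\in J^k:\ \langle\xi,Q\rangle_u=0\text{ for all } Q\in\mathcal I\text{ defined at } u\}.
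\]
These spaces have the following properties, which are immediate from the definition.
\begin{itemize}
\item[(D1)] If $u_n\to u$, $\xi_n\to\xi$ and $\xi_n\in\D^k_{u_n}$, then $\xi\in\D^k_u$.
\item[(D2)] If a word $w$ is defined at $u$, then $w_*\D^k_u\subset\D^k_{w(u)}$.
\item[(D3)] $H_\C\subset\D^1_0$, and $h\odot\D^k_u\subset\D^{k+1}_u$ for $h\in H_\C$.
\item[(D4)] $\Ob$ vanishes on $\D^1_0$.
\end{itemize}

\section{The nonlinear interaction at the zero solution}\label{sec_zero}

We also write $e^{-\theta A}$ for the tensor power of this operator on $E^{(j)}$. By \eqref{eq_exp} it equals $\sum_\alpha e^{-\theta\alpha}P_\alpha$. Here $\alpha$ runs over the sums of $j$ eigenvalues, and $P_\alpha$ projects onto the finite-dimensional span of the monomials
\begin{equation}\label{eq_mono}
\phi_1\odot\dots\odot\phi_j,\qquad A\phi_i=\lambda_i\phi_i,\quad \lambda_1+\dots+\lambda_j=\alpha .
\end{equation}

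Let $U(\theta)$ denote $\Phi^\theta_*$ at $u=0$. These operators form a semigroup on $J^k$ and are block triangular with diagonal blocks $e^{-\theta A}$. The nonzero spectrum of the compact operator $U(1)$ therefore consists of the numbers $e^{-\alpha}$, with $\alpha$ a sum of at most $k$ eigenvalues. Let $\Pi_\alpha$ be the corresponding Riesz projections. They commute with all $U(\theta)$ and are block triangular with diagonal blocks $P_\alpha$. They preserve the closed invariant subspace $\D^k_0$, because the resolvent set of $U(1)$ is connected. Define
\[
G_{k,\alpha}=P_\alpha\tp_k\D^k_0=\tp_k\Pi_\alpha\D^k_0,\qquad G=\C\oplus\bigoplus_{k\ge1,\ \alpha}G_{k,\alpha}.
\]
The sum is algebraic. Thus $G$ is a subspace of the symmetric algebra generated by the eigenfunctions.

\begin{lm}\label{lm_mult}
For $h\in H_\C$ and every eigenvalue $\lambda$, we have $(P_\lambda h)\odot G\subset G$.
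\end{lm}

\begin{proof}
By (D3), $P_\lambda h\in G_{1,\lambda}$. If $\tau\in G_{k,\alpha}$, then $\tau=\tp_k\xi$ with $\xi\in\D^k_0$. By (D3), $h\odot\xi\in\D^{k+1}_0$, and $P_{\alpha+\lambda}(h\odot\tau)=(P_\lambda h)\odot\tau$.
\end{proof}

For a monomial \eqref{eq_mono} and a set $I$ of indices, write $\lambda_I=\sum_{i\in I}\lambda_i$ and $\phi_I=\prod_{i\in I}\phi_i$. We define operators on the symmetric algebra by
\begin{align*}
R(\phi_1\odot\dots\odot\phi_k)&=\sum_{|I|=m}P_{\lambda_I}(\phi_I)\odot\bigodot_{i\notin I}\phi_i,\\
N_\sigma(\phi_1\odot\dots\odot\phi_k)&=\sum_{|I|=2}P_{\lambda_I+\sigma}(\phi_I)\odot\bigodot_{i\notin I}\phi_i,\qquad \sigma\in\R .
\end{align*}
Empty sums are zero. The operator $R$ describes the resonant interaction of $m$ modes. The operator $N_\sigma$ describes the interaction of two modes with mismatch $\sigma$.

\begin{pp}\label{pp_res}
We have $RG\subset G$.
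\end{pp}

\begin{proof}
Let $k\ge m$ and $\tau=\tp_k\xi$ with $\xi\in\Pi_\alpha\D^k_0$. The derivatives $D^j\Phi^1(0)$ vanish for $1<j<m$. For $|I|=m$,
\[
D^m\Phi^1(0)[(\phi_i)_{i\in I}]=m!\,a\int_0^1e^{-(1-s)A}e^{-s\lambda_I}\phi_I\,ds,
\]
and the $P_{\lambda_I}$ component of this function is $m!\,a\,e^{-\lambda_I}P_{\lambda_I}\phi_I$. By \eqref{eq_push}, $U(1)$ acts diagonally on the components of degree greater than $k-m+1$. Since $\xi$ is a generalized eigenvector, these components of $\xi$ lie in the range of $P_\alpha$. Hence
\[
\xi'=(U(1)-e^{-\alpha})\xi\in\D_0^{k-m+1}.
\]
The top component of $\xi'$ is the sum of a vector in the range of $e^{-A}-e^{-\alpha}$ and of the terms of \eqref{eq_push} in which $m$ factors of $\tau$ are merged. Therefore $P_\alpha\tp_{k-m+1}\xi'=m!\,a\,e^{-\alpha}R\tau$.
\end{proof}

\section{The nonlinear interaction along a blow-up solution}\label{sec_blow}

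The function
\[
c(t)=(-t)^{-1/(m-1)},\qquad t<0,
\]
solves $\dot c=ac^m$. We continue it analytically to the closed upper half-plane without the origin, and we identify $c(t)$ with $c(t)\one$. If the segment from $t$ to $t+\theta$ lies in this set, then $\Phi^\theta(c(t))=c(t+\theta)$. The linearized equation along $c$ is solved by $\dot c(t)$ times a solution of the heat equation. Thus, at the point $c(t)$,
\begin{equation}\label{eq_top}
\tp_k\Phi^\theta_*\xi=\Big(\frac{\dot c(t+\theta)}{\dot c(t)}\Big)^ke^{-\theta A}\tp_k\xi .
\end{equation}
The solution $c$ leaves $0$ at $t=-\infty$ and returns to $0$ at $t=+\infty$. We use this to compare $G$ with the spaces $\D^k_{c(t)}$.

\begin{pp}\label{pp_transport}
Let $k\ge1$, and let $\alpha$ be a sum of $k$ eigenvalues.
\begin{itemize}
\item[(a)] Every $\tau\in G_{k,\alpha}$ equals $\tp_k\xi$ for some $\xi\in\D^k_{c(-1)}$.
\item[(b)] If $\xi\in\D^k_{c(1)}$, then $P_\alpha\tp_k\xi\in G_{k,\alpha}$.
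\end{itemize}
\end{pp}

The proof occupies the next three subsections. Fix $k$, $\alpha$, and a number $\gamma>\alpha$ that is not a sum of at most $k$ eigenvalues. Put
\[
\Pi=\sum_{\beta<\gamma}\Pi_\beta,\quad \Pi'=1-\Pi,\quad P=\sum_{\beta<\gamma}P_\beta,\quad W=\Pi\D^k_0\subset\D^k_0,\quad q=\dim W<\infty .
\]

\subsection{An invariant cone}
On $J^k$ we use the equivalent norm $|\xi|=\max\{\|\Pi\xi\|,\|\Pi'\xi\|\}$ and the cone
\[
\K=\{\xi:\ \|\Pi'\xi\|\le\|\Pi\xi\|\}.
\]
A \emph{step} is a time $\theta=s\theta_0$ with $\theta_0\in\{1,1+i,1-i\}$ and $\ell\le s\le2\ell$. The number $\ell$ is fixed in the next lemma.

\begin{lm}\label{lm_cone}
There are $\ell\ge1$ and $r>0$ such that, for every step $\theta=s\theta_0$ and every $\|u\|\le r$, the operator $U=\Phi^\theta_*$ at $u$ is defined and has the following properties.
\begin{itemize}
\item[(a)] If $\xi\in\K\setminus\{0\}$, then $\|\Pi'U\xi\|<\|\Pi U\xi\|$ and $|U\xi|\ge e^{-\gamma s}|\xi|$.
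\item[(b)] If $U\xi\notin\K\setminus\{0\}$, then $|U\xi|\le e^{-\gamma s}|\xi|$.
\end{itemize}
\end{lm}

\begin{proof}
By triangularity, $U(\theta_0)$ has spectral radius less than $e^{-\gamma}$ on $\ran\Pi'$. Its eigenvalues on the finite-dimensional space $\ran\Pi$ have modulus greater than $e^{-\gamma}$. For large $\ell$ and all steps, the semigroup property therefore gives
\[
\|U(\theta)\Pi\xi\|\ge4e^{-\gamma s}\|\Pi\xi\|,\qquad \|U(\theta)\Pi'\xi\|\le\tfrac14e^{-\gamma s}\|\Pi'\xi\| .
\]
The steps form a compact set. So for small $r$ we have $|(U-U(\theta))\xi|\le\frac14e^{-\gamma s}|\xi|$, and then
\[
\|\Pi U\xi\|\ge e^{-\gamma s}\big(4\|\Pi\xi\|-\tfrac14|\xi|\big),\qquad \|\Pi'U\xi\|\le\tfrac12e^{-\gamma s}|\xi| .
\]
Both statements follow.
\end{proof}

\begin{lm}\label{lm_limit}
Let $u_n\to0$, and let $V_n$ be linear subspaces contained in $\D^k_{u_n}\cap\K$. Then $\dim V_n\le q$ for large $n$. If $\dim V_n=q$ for all $n$, then $\Pi V_n\to W$ in the Grassmannian of $\ran\Pi$.
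\end{lm}

\begin{proof}
The projection $\Pi$ is isometric on $V_n$. It suffices to show that if $\xi_n\in V_n$, $|\xi_n|=1$ and $\Pi\xi_n\to\eta$ along a subsequence, then $\eta\in W$. The operators $\Phi^1_*$ at $u_n$ converge in norm to the compact operator $U(1)$. After passing to a further subsequence, $\Phi^1_*\xi_n$ converges to some $\xi$, and $\xi\in\D^k_0$ by (D1) and (D2). Hence $U(1)\eta=\Pi\xi\in W$. Since $U(1)$ is invertible on $\ran\Pi$ and preserves $W$, we get $\eta\in W$.
\end{proof}

\subsection{Subspaces along the blow-up solution}
Let $\osc v$ be the larger of the oscillations of a real function $v$ on $X_1$ and on $X_2$. The semigroup does not increase $\osc$. By \eqref{eq_exp} there is $t_*$ with $\osc e^{-t_*A}v\le\frac12\osc v$ for all $v$. Choose an integer $n_0$ so large that $|c(t)|\le r$ for $|t|\ge n_0\ell/2$ and
\[
e^{Lt_*}\le3/2,\qquad\text{where } L=ma\,r_0^{m-1},\quad r_0=c(-n_0\ell).
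\]
We follow the path with vertices
\[
t_n=n\ell+i\ell\max\{n_0-|n|,0\},\qquad n\in\mathbb Z .
\]
Each $t_{n+1}-t_n$ is a step with $s=\ell$, and $|c(t_n)|\le r$. Let $U_n$ be the operator $\Phi_*^{t_{n+1}-t_n}$ at $c(t_n)$.

\begin{lm}\label{lm_ancient}
There are $q$-dimensional subspaces $V_n\subset\D^k_{c(t_n)}\cap\K$, $n\in\mathbb Z$, such that
\[
U_nV_n=V_{n+1},\qquad \dim(V_n\cap J^{k-1})\ge\dim(W\cap J^{k-1}).
\]
\end{lm}

\begin{proof}
For small $\ep>0$ put $u_\ep(t)=\Phi^t(\ep h_*)\ge0$. Its mean $\bar u$ over $X_1$ is positive and satisfies $\bar u'\ge a\bar u^m$. So there is a first time $T_\ep$ at which $\|u_\ep\|=r_0$. Comparison with constant solutions shows that $T_\ep\to\infty$ as $\ep\to0$.

On $[0,T_\ep]$ we have $\osc(au_\ep^m)\le L\osc u_\ep$. On this interval, Duhamel's formula and Gronwall's inequality give $\osc u_\ep(t+s)\le e^{Ls}\osc u_\ep(t)$, and then
\[
\osc u_\ep(t+t_*)\le\big(\tfrac12+e^{Lt_*}-1\big)\osc u_\ep(t)\le\osc u_\ep(t).
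\]
Thus $\osc u_\ep=O(\ep)$ uniformly on $[0,T_\ep]$. Lemma \ref{lm_words} gives $\Ob u_\ep=0$, so $u_\ep(t)$ is within $O(\ep)$ of a multiple of $\one$. For fixed $s\ge0$, any limit point of $u_\ep(T_\ep-s)$ is therefore a constant in $[0,r_0]$ that the flow carries to $r_0$ in time $s$. Hence
\begin{equation}\label{eq_conv}
u_\ep(T_\ep-s)\to c(-n_0\ell-s)\quad\text{in } E .
\end{equation}

A translation acts as the identity on $J^k$, so $W\subset\D^k_{\ep h_*}\cap\K$. Divide $[0,T_\ep]$ into one step of length in $[\ell,2\ell)$ followed by steps of length $\ell$, and push $W$ forward. By Lemma \ref{lm_cone}(a), the maps are injective on $W$ and its images stay in $\K$. For $n\le-n_0$ and small $\ep$ we obtain $q$-dimensional subspaces
\[
V_{n,\ep}\subset\D^k_{u}\cap\K,\qquad u=u_\ep(T_\ep+(n+n_0)\ell).
\]
A unit vector of $V_{n,\ep}$ is the image of a vector of $V_{n-1,\ep}$ of norm at most $e^{\gamma\ell}$. By \eqref{eq_conv}, the operators involved converge in norm to the compact operator $U_{n-1}$. So, as $\ep\to0$, any sequence of such unit vectors has a convergent subsequence.

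Choose uniformly independent unit bases of the $V_{n,\ep}$ and take a diagonal subsequence. Then $V_{n,\ep}$ converges to a $q$-dimensional space $V_n\subset\K$ for every $n\le-n_0$, and $V_n\subset\D^k_{c(t_n)}$ by (D1). In the same way, the images of $W\cap J^{k-1}$ converge to subspaces of $V_n\cap J^{k-1}$ of the same dimension. In the limit $U_{n-1}V_{n-1}\subset V_n$, and equality holds because $U_{n-1}$ is injective on $V_{n-1}$. For $n\ge-n_0$ we define $V_{n+1}=U_nV_n$ and use Lemma \ref{lm_cone}(a) and (D2).
\end{proof}

\subsection{Proof of Proposition \ref{pp_transport}}
Put $Y_n=\tp_kV_n$ and $Y=\tp_kW=\bigoplus_{\beta<\gamma}G_{k,\beta}$. We claim that
\begin{equation}\label{eq_Y}
Y_n=Y\qquad\text{for all } n .
\end{equation}

A vector in $V_{-n_0}$ has a preimage in $V_{-n_0-j}$ of size $O(e^{\gamma j\ell})$. The scalar factor in \eqref{eq_top} grows only polynomially in $j$, whereas $\|(1-P)e^{-j\ell A}\|=O(e^{-\gamma'j\ell})$ on $E^{(k)}$ for some $\gamma'>\gamma$. Letting $j\to\infty$, we find $Y_{-n_0}\subset\ran P$. The same argument applies at earlier vertices. By \eqref{eq_top},
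\[
Y_n=e^{-(t_n-t_{-n_0})A}Y_{-n_0}\subset\ran P\qquad\text{for all } n .
\]
In particular $\tp_k\Pi V_n=PY_n=Y_n$. Lemma \ref{lm_ancient} gives
\[
\dim Y_n=q-\dim(V_n\cap J^{k-1})\le q-\dim(W\cap J^{k-1})=\dim Y .
\]
On the other hand, $\Pi V_n\to W$ as $n\to\pm\infty$ by Lemma \ref{lm_limit}. So every vector of $Y$ is a limit of vectors of $Y_n$. It follows that $\dim Y_n=\dim Y$ and that $Y_n\to Y$ at both ends.

Now expand a generator of the top exterior power of $Y_{-n_0}$ in eigenvectors of the operator induced by $A$ on the exterior power of $\ran P$. The limits of $Y_n$ as $n\to+\infty$ and as $n\to-\infty$ are represented by the components with the lowest and the highest eigenvalue. Since the two limits agree, there is only one component. Thus $Y_n$ does not depend on $n$, and \eqref{eq_Y} follows.

For (a), use \eqref{eq_Y} to choose a vector in $V_{-n_0}$ with top component $\tau$. Push it along the real axis to $c(-1)$. By \eqref{eq_top}, this multiplies $\tau$ by a nonzero scalar.

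For (b), push $\xi$ along the real axis to $c(t_{n_0})$. This multiplies $P_\alpha\tp_k\xi$ by a nonzero scalar, so we may assume that $\xi\in\D^k_{c(t_{n_0})}$. If $\xi\in V_{n_0}$, we are done by \eqref{eq_Y}. Otherwise $V=V_{n_0}+\C\xi$ has dimension $q+1$.

Suppose that every nonzero vector of $V$ has a forward image $U_n\cdots U_{n_0}v$ in $\K\setminus\{0\}$. By Lemma \ref{lm_cone}(a), all later images satisfy the strict inequality $\|\Pi'\cdot\|<\|\Pi\cdot\|$, which is an open condition. The unit sphere of $V$ is compact. So for all large $n$ the image of $V$ is a subspace of dimension $q+1$ in $\D^k_{c(t_{n+1})}\cap\K$. This contradicts Lemma \ref{lm_limit}.

Hence some nonzero vector of $V$ has no forward image in $\K\setminus\{0\}$. It is not in $V_{n_0}$, so we may write it as $\xi-\xi'$ with $\xi'\in V_{n_0}$. By Lemma \ref{lm_cone}(b), its image after $j$ steps is $O(e^{-\gamma j\ell})$. Since $\alpha<\gamma$ and $|\dot c|$ decays only polynomially, \eqref{eq_top} forces $P_\alpha\tp_k(\xi-\xi')=0$. Finally, $P_\alpha\tp_k\xi'\in G_{k,\alpha}$ by \eqref{eq_Y}. \qed

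\subsection{The two continuations}

\begin{pp}\label{pp_nonres}
We have $N_\sigma G\subset G$ for every $\sigma\ne0$.
\end{pp}

\begin{proof}
Let $\Gamma_\pm$ be the polygonal paths from $-1$ through $\pm i$ to $1$. Let $c_\pm$ be the continuations of $c$ along them, so that $c_+=c$. Both satisfy $c_\pm^{m-1}=-1/t$. Hence $c(1)=\zeta c_-(1)$ and $\dot c(1)=\zeta\dot c_-(1)$ for some $\zeta$ with $\zeta^{m-1}=1$. The two words
\[
\Theta_+=\Phi^{1-i}\circ\Phi^{1+i},\qquad \Theta_-=\zeta\,\Phi^{1+i}\circ\Phi^{1-i}
\]
both map $c(-1)$ to $c(1)$. In the variable $v$ defined by $u=c_\pm(t)+\dot c_\pm(t)v$, they are given by solving one and the same equation,
\[
\partial_tv+Av=\frac{m}{2(m-1)t^2}\,v^2+O(v^3),
\]
along $\Gamma_+$ and along $\Gamma_-$. This change of variable only multiplies each $E^{(j)}$ by a nonzero scalar at $t=\pm1$, so we compute in it.

The first derivatives of $\Theta_+$ and $\Theta_-$ both equal $e^{-2A}$. Let $\phi,\phi'$ be eigenfunctions with eigenvalues $\lambda,\lambda'$, and let $\nu=\lambda+\lambda'+\sigma$. Duhamel's formula gives
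\[
P_\nu D^2\Theta_\pm[\phi,\phi']=\frac{m}{m-1}\,e^{-\nu-\lambda-\lambda'}\Big(\int_{\Gamma_\pm}\frac{e^{\sigma t}}{t^2}\,dt\Big)P_\nu(\phi\phi').
\]
The integral over $\Gamma_-$ minus the integral over $\Gamma_+$ equals $2\pi i\sigma$.

Let $k\ge2$ and $\tau\in G_{k,\alpha}$. By Proposition \ref{pp_transport}(a), $\tau=\tp_k\xi$ with $\xi\in\D^k_{c(-1)}$. The vector $\xi'=(\Theta_-)_*\xi-(\Theta_+)_*\xi$ lies in $\D^k_{c(1)}$ by (D2). The diagonal blocks cancel, so $\xi'\in\D^{k-1}_{c(1)}$, and its top component comes only from merging two factors of $\tau$. By \eqref{eq_push} and the computation above,
\[
P_{\alpha+\sigma}\tp_{k-1}\xi'=C\sigma e^{-2\alpha-\sigma}N_\sigma\tau,\qquad C\ne0 .
\]
Proposition \ref{pp_transport}(b), applied with $k-1$, gives $N_\sigma\tau\in G$.
\end{proof}

\section{The recovery of the medium}\label{sec_rec}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that (ii) holds. The Picard iterates for \eqref{eq_problem} on $X_k$ take values in $\B_k$, and $\mathcal J$ maps the iterates on $X_1$ to those on $X_2$. Hence $\mathcal Ju_1(T)=u_2(T)$, which gives (i).

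Suppose that (i) holds. Write $M_\phi$ for the operator $\tau\mapsto\phi\odot\tau$, and let $\mathcal S$ be the span of the eigenfunctions $\phi$ on $X$ with $M_\phi G\subset G$. Applying $M_\phi$ to $1\in G$ shows that $\mathcal S\subset\D^1_0$. So $\Ob$ vanishes on $\mathcal S$ by (D4).

By Lemma \ref{lm_mult}, $P_\lambda h\in\mathcal S$ for all $h\in H$ and all $\lambda$. The function $P_0h_*$ is a positive constant on each $X_k$, and the two constants agree because $\Ob P_0h_*=0$. Thus $\one\in\mathcal S$.

Let $\phi,\phi'\in\mathcal S$ be eigenfunctions with eigenvalues $\lambda,\lambda'$. The definitions of $N_\sigma$ and $R$ give
\begin{align*}
[[N_\sigma,M_\phi],M_{\phi'}]&=M_{P_{\lambda+\lambda'+\sigma}(\phi\phi')},\\
[\cdots[[[R,M_\phi],M_{\phi'}],M_\one],\dots,M_\one]&=M_{P_{\lambda+\lambda'}(\phi\phi')},
\end{align*}
where $M_\one$ occurs $m-2$ times. By Propositions \ref{pp_res} and \ref{pp_nonres}, the left sides preserve $G$, the first one for $\sigma\ne0$. Hence $P_\nu(\phi\phi')\in\mathcal S$ for every $\nu$.

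If all eigencomponents of a function $b\in E$ lie in $\mathcal S$, then $b$ lies in the closure $\overline{\mathcal S}$, by \eqref{eq_exp} and strong continuity. Therefore $\overline{\mathcal S}$ is a closed algebra that contains $\one$ and $H$ and is invariant under $e^{-tA}$. So it contains the reduced algebra $\B\subset C(X;\R)$ of the disjoint union. We conclude that
\[
b_1(x_1)=b_2(x_2)\qquad\text{for all } b=(b_1,b_2)\in\B .
\]
Apply this to $e^{-tA}b^{2n}$ and let $t\to\infty$. This gives $\int b_1^{2n}\,d\mu_1=\int b_2^{2n}\,d\mu_2$. Letting $n\to\infty$, we obtain $\|b_1\|=\|b_2\|$.

The restriction maps $\B\to C(X_k;\R)$ are thus isometric. Their images are closed invariant algebras containing the constants and $\iota_kH$, so they contain $\B_k$. The preimage of $\B_k$ is also a closed invariant algebra containing $\one$ and $H$, so it is all of $\B$. Hence $\B$ is the graph of an isometric isomorphism $\mathcal J:\B_1\to\B_2$, and $\mathcal J$ has the properties listed in (ii).
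\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $H=C_c(\omega_2;\R)$, with $\iota_2h=h$ and $\iota_1h=h\circ\psi$, both extended by zero. By Proposition \ref{pp_reduced}, $\B_k=C(M_k;\R)$. The isomorphism given by Theorem \ref{thm2} is then of the form $\mathcal Jb=b\circ\Psi^{-1}$ for a homeomorphism $\Psi:M_1\to M_2$. The first and third identities in (ii) say that $\Psi$ extends $\psi$ and that $\Psi(x_1)=x_2$.

Letting $t\to\infty$ in the second identity gives $\Psi_*\mu_1=\mu_2$. It follows that $\Psi$ preserves the heat kernels and the Dirichlet forms $\mathcal E_k$. By the third fact in Section \ref{subsec_rough}, it preserves the intrinsic distances, so it is bi-Lipschitz. For real Lipschitz functions $b$ and $w$ we have
\[
\int b\,|dw|_{g_k}^2\,d\mu_k=\mathcal E_k(w,bw)-\tfrac12\mathcal E_k(w^2,b).
\]
Therefore $|d(w\circ\Psi)|_{g_1}=|dw|_{g_2}\circ\Psi$ almost everywhere. Let $w$ run through local coordinate functions and their pairwise sums. The chain rule gives $\Psi^*g_2=g_1$ almost everywhere.
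\end{proof}

\end{document}
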